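\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem{defi}[thm]{Definition}
\newtheorem{claim}{Claim}
\newtheorem*{mainthm}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sv}{sv}
\DeclareMathOperator{\spr}{sp}

\begin{document}

\title[The optimal Yomdin inequality]{The optimal Yomdin inequality for $C^r$ maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best possible bound on the volume growth of $k$-discs under a $C^r$ map in terms of its topological entropy $h$ and the growth rate $R$ of its derivative. It is $\max_{0\le j\le k}\left(\min(h,jR)+(k-j)R/r\right)$, which is smaller than Yomdin's bound $h+kR/r$ whenever $h>0$. This gives new cases of Shub's entropy conjecture, and upper semicontinuity of the entropy at $C^r$ maps of large entropy in any dimension. The bound is also optimal for the action on homology, except possibly when $h/R$ lies in an explicit interval of length one.
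\end{abstract}

\maketitle

\section{Introduction}

This paper is about how far volume growth and homological growth can exceed topological entropy in finite smoothness. Throughout, $1<r<+\infty$ is a real number, $M$ is a closed smooth manifold of dimension $d$ or the unit interval, and $f:M\to M$ is a $C^r$ map, possibly noninvertible. We begin with the known results.

A $k$-\textbf{disc} is a map $\sigma:[0,1]^k\to M$ whose derivatives up to order $r$ are bounded by one (see Section 2). Counting volume with multiplicity, we put
$$v_k(f):=\limsup_n\frac1n\log\sup_\sigma\vol(f^n\circ\sigma),\qquad R(f):=\lim_n\frac1n\log^+\|Df^n\|_\infty ,$$
where the supremum is over all $k$-discs. Let $\spr_k(f)$ be the spectral radius of $f_*$ on $H_k(M;\R)$. Integration of closed forms over cycles gives $\log\spr_k(f)\le v_k(f)$. Y.~Yomdin \cite{Y87}, see also \cite{Gr}, proved that
\begin{equation}\label{yomdin}
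v_k(f)\le h_{top}(f)+\frac{kR(f)}{r}.
\end{equation}
In this way he obtained M.~Shub's entropy conjecture \cite{Sh}, $\log\spr_k(f)\le h_{top}(f)$, for $C^\infty$ maps. For $C^1$ maps the conjecture holds when $k=1$ \cite{Man} and when $k=d$ \cite{MP}, but a $C^1$ counterexample with $k=2$ was recently given by OpenAI \cite{OAI}. For volumes, the error term in (\ref{yomdin}) is known to be sharp at zero entropy \cite{Y87}. This leaves two problems: to find the correct inequality when the entropy is positive, and to decide how much of the error term is needed for homology.

The first problem has been studied in low dimensions, where the sum can be replaced by a maximum. Y.~Zang \cite{Z} bounded the length growth of curves under a $C^r$ surface diffeomorphism by $\max(h_{top}(f),R(f)/r)$. He deduced that O.~Kozlovski's integral formula for the entropy of $C^\infty$ maps \cite{Ko} holds for these diffeomorphisms when $h_{top}(f)\ge R(f)/r$. He asked whether it holds for interval maps and raised the problem of higher dimensions. Earlier, D.~Burguet had shown that the same maximum bounds the upper limit of the entropy of perturbations of $f$, for interval and circle maps \cite{B15} and for surface diffeomorphisms \cite{B24}. In higher dimensions, reparametrizations due to S.~Ben Ovadia and D.~Burguet separate $k$-dimensional growth from lower dimensional growth (see \cite{BLT}). Their error term is larger than that of (\ref{yomdin}), which does no harm for the $C^\infty$ diffeomorphisms of \cite{BLT}.

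We solve the first problem in all dimensions. For $h,R\ge0$ let
$$\Phi_k(h,R):=\max_{0\le j\le k}\left(\min(h,jR)+(k-j)\frac Rr\right).$$

\begin{mainthm}
Let $f$ be a $C^r$ map of $M$ and let $1\le k\le d$. Then
$$v_k(f)\le\Phi_k\big(h_{top}(f),R(f)\big).$$
The same number bounds $\limsup v_k(f')$ as $f'$ tends to $f$ in the $C^1$ topology within a $C^r$ bounded set.
\end{mainthm}

Note that $\Phi_1(h,R)\le\max(h,R/r)$ and that
\begin{equation}\label{simple}
\Phi_k(h,R)\le\Big(1-\frac1r\Big)h+\frac{kR}r,\qquad \Phi_k(h,R)\le\max\Big(h,\Big(k-1+\frac1r\Big)R\Big).
\end{equation}
By the first inequality, the Main Theorem improves (\ref{yomdin}) for every map of positive entropy. The second one gives the following case of the entropy conjecture.

\begin{cor}\label{shub}
If $\log\spr_k(f)>(k-1+\frac1r)R(f)$, or if $h_{top}(f)\ge(k-1+\frac1r)R(f)$, then $\log\spr_k(f)\le h_{top}(f)$.
\end{cor}

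The next corollary extends to all dimensions the semicontinuity theorems of \cite{B15,B24} and the integral formula of \cite{Z}. For $d=1$ it answers Zang's question. We write $\wedge Df^n$ for the action of $Df^n$ on the full exterior algebra.

\begin{cor}\label{jumps}
Let $d'=d-1$ if $f$ is a diffeomorphism of a closed manifold, and $d'=d$ otherwise. With $f'\to f$ as in the Main Theorem,
$$\limsup_{f'\to f}h_{top}(f')\le\Phi_{d'}\big(h_{top}(f),R(f)\big).$$
If $h_{top}(f)\ge(d'-1+\frac1r)R(f)$, then the entropy is upper semicontinuous at $f$ in the $C^r$ topology, and
$$h_{top}(f)=\limsup_n\frac1n\log\int_M\|\wedge Df^n\|\,dx.$$
\end{cor}

The function $\Phi_k$ cannot be lowered. Outside one range of entropies this remains true if one only wants to bound the action on homology.

\begin{prop}\label{sharp}
Let $k\ge1$ and $\rho\ge0$. Let $\mathcal F_\rho$ be the class of all $C^r$ maps $f$ of closed manifolds of dimension at least $k$ with $R(f)>0$ and $h_{top}(f)\le\rho R(f)$. Then
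$$\sup_{f\in\mathcal F_\rho}\frac{v_k(f)}{R(f)}=\Phi_k(\rho,1).$$
If $\rho\notin\left(k-2+\frac1r,\,k-1+\frac1r\right)$, we also have
$$\sup_{f\in\mathcal F_\rho}\frac{\log\spr_k(f)}{R(f)}=\Phi_k(\rho,1).$$
\end{prop}

The case $\rho=0$ answers the second problem: for $k\ge2$, the least constant $c$ such that $\log\spr_k(f)\le h_{top}(f)+cR(f)$ for all $C^r$ maps is $k/r$. In particular the entropy conjecture fails for every finite $r$. Our zero entropy examples are noninvertible and have dimension $3k+1$. We make no claim of optimality for diffeomorphisms or on a prescribed manifold. For $k\ge2$ we have not determined the homological supremum in the excluded interval. A positive answer to the following question would do so.

\begin{ques}
Let $k\ge2$. Does every $C^r$ map satisfy
$$\log\spr_k(f)\le\max\Big(h_{top}(f),\Big(k-2+\frac2r\Big)R(f)\Big)?$$
\end{ques}

The idea behind the Main Theorem is that a direction of a disc contributes either to the entropy or to the error term, but not to both at once. While $j$ directions have been stretched at a rate exceeding $R/r$, they contribute at most $\min(h,jR)$, and each of the others contributes at most $R/r$. In Section 2 we prove this along orbit segments whose Bowen balls have a simple shape. In Section 3 we show that such segments fill almost all of every long orbit, and we deduce the Main Theorem and Corollary \ref{jumps}. The examples are built in Section 4.

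\section{Reparametrization of discs along taut sets}

We embed $M$ in some $\R^D$ and put $I^k=[0,1]^k$. Let $t>1$ and $m=\lceil t\rceil-1$. For a map $\varphi$ on a convex set, $\|\varphi\|_t$ is the maximum of the sup norms of $D\varphi,\dots,D^m\varphi$ and of the H\"older constant of $D^m\varphi$ for the exponent $t-m\in(0,1]$. We put $|\varphi|_t=\max(\|\varphi\|_t,\sup|\varphi|)$. A disc is a map $\sigma:I^k\to M$ with $\|\sigma\|_r\le1$. We often write compositions as products.

In this section $s\ge r$ is an integer. A \textbf{chart} is a map $\psi:I^k\to I^k$ with $\|\psi\|_s\le1$, and a family of charts \textbf{covers} a set if their images do. The letter $C$ denotes constants depending only on $k,D,r,s$. We put $\beta=\min(1,r-1)$. The singular values of a linear map $L$ on $\R^k$ are $\sv_1(L)\ge\dots\ge\sv_k(L)$, and $\sv_{k+1}(L):=0$.

For $2\le A\le\Lambda$, an \textbf{$(A,\Lambda)$-map} is a map $g:\R^D\to\R^D$ with $g(M)\subset M$ and $\|g\|_r\le\Lambda$ such that
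$$\|Dg(x)\|\le A\quad\text{and}\quad|gx-gx'|\le A|x-x'|\qquad\text{for }x,x'\in M.$$
By the chain rule, $\|\varphi\psi\|_t\le C\|\varphi\|_t$ for a chart $\psi$ and $t\in\{r,s\}$. Likewise $\|g\sigma\|_r\le C\Lambda$ for a disc $\sigma$. If $\|\varphi\|_t\le B$, cutting $I^k$ into $\lceil B\rceil^k$ equal cubes and rescaling them gives maps of norm at most one. Hence:

\medskip
\textbf{Fact 0:} For any disc $\sigma$, the cube $I^k$ is covered by at most $(C\Lambda)^k$ homothetic charts $\psi$ such that $g\sigma\psi$ is a disc.

\subsection{Two theorems of Yomdin}
We use the reparametrization lemma and the quantitative Sard theorem in the following forms.

\begin{thm}[\cite{Y87,Gr}, see also \cite{B08}]\label{YG}
Let $\varphi:I^k\to\R^D$ satisfy $\|\varphi\|_s\le B$, with $B\ge1$. Then $\{|\varphi|\le2\}$ is covered by at most $CB^{k/s}$ charts $\theta$ with $\|\varphi\theta\|_s\le1$.
\end{thm}

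\begin{thm}[\cite{Y83}, {\cite[Chapter 7]{YC}}]\label{QS}
Let $P:\R^k\to\R^D$ be a polynomial map of degree at most $s$, and let $c_1\ge\dots\ge c_k\ge0$. Let $\Sigma$ be a subset of a ball of radius $b$ on which $\sv_i(DP)\le c_i$ for all $i$. Then for any $\delta>0$ the set $P(\Sigma)$ is covered by at most $C\sum_{i=0}^kc_1\cdots c_i\,(b/\delta)^i$ balls of radius $\delta$.
\end{thm}

The next lemma is Yomdin's passage from polynomials to smooth maps. We also record the size of the pieces in the source.

\begin{lem}\label{sard}
Let $t\in\{r,s\}$, $0\le j\le k$ and $0<\delta\le1$. Let $\varphi:I^k\to\R^D$ satisfy $\|\varphi\|_t\le1$. Then $\{\sv_{j+1}(D\varphi)\le\delta\}$ is a union of at most $C\delta^{-j-(k-j)/t}$ sets $W$ with $\diam W\le\delta^{1/t}$ and $\diam\varphi(W)\le\delta$.
\end{lem}

\begin{proof}
Put $b=\delta^{1/t}$ and cut $I^k$ into at most $Cb^{-k}$ cubes of diameter at most $b$. On each cube, a Taylor polynomial $P$ of degree $\lceil t\rceil-1$ satisfies $|\varphi-P|\le\delta$ and $\|D\varphi-DP\|\le\delta/b$. Apply Theorem \ref{QS} with $c_i=2$ for $i\le j$ and $c_i=2\delta/b$ for $i>j$. The part of our set in this cube splits into at most $C(b/\delta)^j$ pieces whose $\varphi$-images have diameter at most $\delta$. Finally $b^{-k}(b/\delta)^j=\delta^{-j-(k-j)/t}$.
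\end{proof}

\subsection{Tubes of growing width}
Inside a tube whose width grows by a factor of order $A^{1/r}$ at each step, a $C^r$ map behaves like a $C^s$ map.

\begin{lem}\label{tube}
There is $C_1=C_1(k,D,r,s)\ge1$ with the following property. Let $g$ be an $(A,\Lambda)$-map and $\sigma$ a disc. Let $a,\delta>0$ and $n\ge0$ satisfy $a^r\ge C_1A$ and $\Lambda(\delta a^n)^\beta\le1$. Let $\alpha:I^k\to I^k$ be a homothety of ratio at most $\delta$, let $y_0\in I^k$ and put $x_m=g^m\sigma\alpha(y_0)$. Then
$$Y=\{y\in I^k:\ |g^m\sigma\alpha(y)-x_m|\le\delta a^m\text{ for }0\le m\le n\}$$
is covered by at most $(CA^{k/s})^n$ charts $\psi$ with $\|g^n\sigma\alpha\psi\|_r\le C$.
\end{lem}

\begin{proof}
Put $\delta_m=\delta a^m$. For $m\le n$ we have $\Lambda\delta_m\le1$ and $\Lambda\delta_m^r\le\delta_m$. We show by induction that $Y$ is covered by at most $(CA^{k/s})^m$ charts $\psi$ for which
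\begin{equation}\label{split}
\varphi:=g^m\sigma\alpha\psi-x_m=P+E,\qquad|P|_s\le C_0\delta_m,\quad|E|_r\le C_0\Lambda\delta_m^r.
\end{equation}
For $m=0$ take $\psi=\mathrm{id}$, and let $P$ be the Taylor polynomial of $\varphi$ of degree $\lceil r\rceil-1$ at $y_0$. This fixes $C_0$, which we choose at least $2+\sqrt k$.

Assume (\ref{split}) for some $m<n$, so that $|\varphi|_r\le2C_0\delta_m$. Write
$$g(x_m+w)-x_{m+1}=T(w)+Q(w),$$
where $T$ is the Taylor polynomial of degree $\lceil r\rceil-1$ at $0$. It has no constant term, its linear part has norm at most $A$, and its other homogeneous parts have norm at most $\Lambda$. Moreover $\|D^lQ(w)\|\le\Lambda|w|^{r-l}$ for $0\le l<r$, and the top derivative of $Q$ has H\"older constant at most $\Lambda$. The chain and product rules give
\begin{align*}
|T\circ P|_s&\le C(A\delta_m+\Lambda\delta_m^2)\le CA\delta_m,\\
|T\circ\varphi-T\circ P|_r&\le C(A+\Lambda\delta_m)|E|_r\le CA\Lambda\delta_m^r,\\
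|Q\circ\varphi|_r&\le C\Lambda\delta_m^r.
\end{align*}
Thus $g^{m+1}\sigma\alpha\psi-x_{m+1}=T\circ P+E'$, where $|E'\theta|_r\le CA\Lambda\delta_m^r$ for every chart $\theta$. We take for $C_1$ this last constant, so that $|E'\theta|_r\le\Lambda\delta_{m+1}^r\le\delta_{m+1}$.

In particular $|T\circ P|\le2\delta_{m+1}$ on $\psi^{-1}Y$. Theorem \ref{YG}, applied to $T\circ P/\delta_{m+1}$, covers $\psi^{-1}Y$ by at most $CA^{k/s}$ charts $\theta$ with $\|TP\theta\|_s\le\delta_{m+1}$. We discard those whose image misses $\psi^{-1}Y$. The others satisfy $|TP\theta|_s\le C_0\delta_{m+1}$. Since $\|\psi\theta\|_s\le C$, a subdivision into at most $C$ cubes turns $\psi\theta$ into charts, and it increases none of the norms. This proves (\ref{split}) for $m+1$.
\end{proof}

\subsection{Main proposition}
Two points of a Bowen ball may drift apart and then come together again, so they need not lie in such a tube. We single out the sets where this does not happen.

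\begin{defi}\label{taut}
A set $Z\subset M$ is \textbf{$(a,\varepsilon,\ell,\gamma)$-taut} for $g$ if, for all $x,x'\in Z$ and $0\le i\le\ell$, the conditions
$$|x-x'|\le a^{-i}\qquad\text{and}\qquad\max_{0\le m\le i}|g^mx-g^mx'|\le\varepsilon$$
imply $|g^mx-g^mx'|\le a^{m-i+\gamma\ell}$ for $0\le m\le i$.
\end{defi}

Let $\eta>0$ be the inverse of an integer, with $\eta\le1-1/r$. We put $K=\eta^{-2}$ and fix $s\ge r$ with $k/s\le\eta^3/4$.

\begin{prop}\label{main}
There is $A_0$ such that for all $\Lambda\ge A\ge A_0$ there is $\gamma>0$ with the following property. Let $0<\varepsilon\le1$, let $\Delta$ be an integer which is large in terms of $\eta,A,\Lambda,\varepsilon$, and put $\ell=K\Delta$. Let $g$ be an $(A,\Lambda)$-map, let $H\ge0$ and let $(C_1A)^{1/r}\le a\le A^{1/r+\eta}$. Assume that
\begin{itemize}
\item $M$ is a union of at most $e^{\Delta H}$ sets $W$ with $\diam g^mW\le\varepsilon$ for $0\le m\le\Delta$;
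\item $Z$ is $(a,\varepsilon,\ell,\gamma)$-taut for $g$.
\end{itemize}
Then for any disc $\sigma$, the set $\sigma^{-1}Z$ is covered by at most
$$e^{\ell\,\Phi_k(H,\log A)}A^{(k+2)^2\eta\ell}$$
charts $\psi$ such that $g^\ell\sigma\psi$ is a disc.
\end{prop}

\begin{proof}
We take $A_0\ge2^r$, so that $2\le a\le A$. Time is cut into $K$ steps of length $\Delta$, starting at $i=0,\Delta,\dots,(K-1)\Delta$.

For $y\in I^k$ and $\lambda\in\{A^{-2q\Delta}:0\le q<1/\eta\}$, with $q$ an integer, consider the linear maps
$$B_i(y)=\lambda a^{-i}D(g^i\sigma)(y).$$
The step starting at $i$ is \textbf{undecided} if $B_i(y)$ has a singular value in $(A^{-\Delta},A^\Delta)$. Otherwise its \textbf{rank} is the number of singular values which are at least $A^\Delta$. Each of the $kK$ singular values involved lies in this interval for at most one $\lambda$. So for each $y$ we can choose $\lambda$ such that at most $k\eta K$ steps are undecided.

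We label $y$ by this $\lambda$, the list of undecided steps and the ranks of the others. There are at most $\eta^{-1}(k+2)^K$ labels. Fix one, and let $Y$ be the set of points of $\sigma^{-1}Z$ which carry it. A \textbf{cell of time $i$} is a nonempty set $S\subset Y$ with
$$\diam S\le\lambda a^{-i}\qquad\text{and}\qquad\diam g^m\sigma(S)\le\varepsilon\quad\text{for }0\le m\le i.$$
For such a cell we choose a homothety $\alpha:I^k\to I^k$ of ratio $\lambda a^{-i}$ whose image contains $S$.

\begin{claim}\label{c1}
If $S$ is a cell of time $i\le\ell$, then $\alpha^{-1}S$ is covered by at most $A^{\eta\Delta}$ charts $\psi$ such that $g^i\sigma\alpha\psi$ is a disc.
\end{claim}

Put $\delta=a^{-i+\gamma\ell}$. Since $\sigma$ is $1$-Lipschitz and $Z$ is taut, $\diam g^m\sigma(S)\le\delta a^m$ for $m\le i$. Let $n$ be the largest integer with $\Lambda(\delta a^n)^\beta\le1$. For large $\ell$ we have $0\le i-n\le2\gamma\ell$. If $n\ge0$, we apply Lemma \ref{tube} up to time $n$, subdivide to get discs, and then apply Fact 0 up to time $i$. If $n<0$, we only apply Fact 0, starting from the disc $\sigma\alpha$. The number of charts is at most
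$$C\,(CA^{k/s})^\ell\,(C\Lambda)^{2k\gamma\ell}.$$
We choose $A_0$ so that $CA^{k/s}\le A^{\eta^3/2}$, and then $\gamma$ so that $(C\Lambda)^{2k\gamma}\le A^{\eta^3/4}$. As $\eta^3\ell=\eta\Delta$, Claim \ref{c1} follows for large $\Delta$.

\begin{claim}\label{c2}
Let $S$ be a cell of time $i$, where $i$ is the start of a step. Then $S$ is a union of at most $C\varepsilon^{-D}A^{(k+2)\eta\Delta}N$ cells of time $i+\Delta$, where $N=A^{k\Delta}$ if the step is undecided, and
$$N=\min\big(e^{\Delta H},A^{j\Delta}\big)\,A^{(k-j)\Delta/r}$$
if it has rank $j$.
\end{claim}

Let $\psi$ be one of the charts of Claim \ref{c1}. Put $\varphi=g^i\sigma\alpha\psi$ and $\Sigma=(\alpha\psi)^{-1}S$. We have
\begin{equation}\label{chain}
D\varphi(u)=B_i(\alpha\psi(u))\,D\psi(u),\qquad\|D\varphi\|\le1,\qquad\|D\psi\|\le1.
\end{equation}
Suppose that the step has rank $j$. We cut $\Sigma$ in two different ways.

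First, (\ref{chain}) gives $\sv_{j+1}(D\varphi)\le A^{-\Delta}$ on $\Sigma$. Apply Lemma \ref{sard} to $\varphi$ with $t=r$ and $\delta=A^{-\Delta}$. It cuts $\Sigma$ into at most $CA^{j\Delta+(k-j)\Delta/r}$ sets of diameter at most $A^{-\Delta/r}$, whose $\varphi$-images have diameter at most $A^{-\Delta}$. As $a\le A^{1/r+\eta}$, each of them splits into at most $C\varepsilon^{-D}A^{k\eta\Delta}$ sets $\Sigma'$ with
$$\diam\Sigma'\le a^{-\Delta}\qquad\text{and}\qquad\diam\varphi(\Sigma')\le\varepsilon A^{-\Delta}.$$
Since $g$ is $A$-Lipschitz on $M$, the sets $\alpha\psi(\Sigma')$ are cells of time $i+\Delta$. With $j=k$ this argument needs no assumption on $B_i$, so it also handles undecided steps.

Second, we have $\sv_{k-j+1}(D\psi)\le A^{-\Delta}\le a^{-\Delta}$ on $\Sigma$. Otherwise $D\psi$ would multiply lengths by more than $A^{-\Delta}$ on a subspace of dimension $k-j+1$. The image of this subspace would meet nontrivially a $j$-dimensional subspace which $B_i$ expands by at least $A^\Delta$, contrary to $\|D\varphi\|\le1$. Now apply Lemma \ref{sard} to the chart $\psi$ itself, with $t=s$, $\delta=a^{-\Delta}$ and $k-j$ in place of $j$. It cuts $\Sigma$ into at most
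$$Ca^{(k-j+j/s)\Delta}\le CA^{(k-j)\Delta/r+(k+1)\eta\Delta}$$
sets $\Sigma'$ with $\diam\psi(\Sigma')\le a^{-\Delta}$. With $W$ as in the first assumption, the nonempty sets $\alpha\psi(\Sigma'\cap\varphi^{-1}W)$ are cells of time $i+\Delta$.

Taking the better of the two counts and summing over $\psi$ proves Claim \ref{c2}.

\medskip
For a step which has a rank, $N\le e^{\Delta\Phi_k(H,\log A)}$. The product of the numbers $N$ over the undecided steps is at most $A^{k^2\eta\ell}$. The set $Y$ is a union of at most $C(\varepsilon\lambda)^{-k}\le C\varepsilon^{-k}A^{2k\eta\ell}$ cells of time $0$. We apply Claim \ref{c2} to each of the $K$ steps, apply Claim \ref{c1} at time $\ell$, and sum over the labels. The number of charts $\alpha\psi$ so obtained is at most
$$e^{\ell\,\Phi_k(H,\log A)}A^{(k^2+3k+3)\eta\ell}$$
times a factor independent of $\Delta$. For large $\Delta$ this factor is less than $A^{\eta\ell}$.
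\end{proof}

\section{Proof of the Main Theorem via Pesin blocks}

\subsection{Typical points lie in few taut sets}

\begin{prop}\label{pesin}
Let $g$ be an $(A,\Lambda)$-map, let $a_0\ge2$ and $\gamma>0$. There are countably many pairs $(a_\nu,\varepsilon_\nu)\in[a_0,2a_0]\times(0,1]$ and open sets $U_{\nu,\ell}\subset M$ such that:
\begin{enumerate}
\item for every ergodic measure of $g|_M$ and almost every $x$, there is $\nu$ with $x\in U_{\nu,\ell}$ for all large $\ell$;
\item for every $\nu$ and all large $\ell$, the set $U_{\nu,\ell}$ is a union of at most $e^{\gamma\ell}$ sets which are $(a_\nu,\varepsilon_\nu,\ell,\gamma)$-taut for every self-map of $M$ in a $C^0$ neighborhood of $g|_M$. This neighborhood may depend on $\nu$ and $\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a small $\vartheta>0$, depending only on $a_0,\gamma,\Lambda,D,r$. The index $\nu$ is a pair $(a,J)$, with $a\in[a_0,2a_0]$ rational and $J\ge1$ an integer. Put $b_n=(J\Lambda^n)^{-3/\beta}$, $a_\nu=a$ and $\varepsilon_\nu=b_1/2$.

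Let $G_{\nu,\ell}$ be the set of $x\in M$ for which one can choose the following data:
\begin{itemize}
\item a set of \textbf{marked times} in $\{0,\dots,\ell\}$, which contains $0$ and omits at most $\vartheta\ell$ times;
\item for each marked $m$, a splitting $\R^D=E_m\oplus V_m$ and a norm of the form $\|w\|_m=\max(\|w^E\|_m,\|w^V\|_m)$ with $J^{-1}|w|\le\|w\|_m\le J|w|$.
\end{itemize}
For consecutive marked times $m<m'$, with $n=m'-m$, we require that $L=Dg^n(g^mx)$ map $E_m$ into $E_{m'}$ and $V_m$ into $V_{m'}$, and that
$$\|Lw\|_{m'}\ge(a+\tfrac1J)^n\|w\|_m\ \text{ on }E_m,\qquad\|Lw\|_{m'}\le(a-\tfrac1J)^n\|w\|_m\ \text{ on }V_m.$$

\underline{\textit{Step 1:}} property (1) holds for the sets $G_{\nu,\ell}$.

Given an ergodic measure, choose $a$ so that $\log a$ is not a Lyapunov exponent of the cocycle $Dg$ on $\R^D$. Choose $1<a_-<a<a_+$ with no exponent in $[\log a_-,\log a_+]$. Over the natural extension, this bounded cocycle has a measurable invariant Oseledets splitting, even though its matrices may be singular \cite{FLQ}. Let $E$ be the sum of the spaces with exponent larger than $\log a$, and $V$ the sum of the others.

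On $E$ the cocycle is invertible. Its exponents there are finite, so the logarithm of its determinant is integrable, and hence so is the logarithm of the norm of its inverse. The two-sided Oseledets theorem therefore applies on $E$. It follows that
$$\sup_{n\ge0}a_+^n|Dg^{-n}w|\quad(w\in E),\qquad\sup_{n\ge0}a_-^{-n}|Dg^nw|\quad(w\in V)$$
define measurable norms almost everywhere. The cocycle expands the first by at least $a_+$ and the second by at most $a_-$.

Let $\Omega_J$ be the set where the maximum of these two norms is within a factor $J$ of the Euclidean norm. For almost every point we can take $J$ so large that the point lies in $\Omega_J$, that $\Omega_J$ has measure greater than $1-\vartheta$, and that $a_-\le a-1/J$ and $a+1/J\le a_+$. We mark the times of visit to $\Omega_J$ and conclude by the ergodic theorem.

\medskip
\underline{\textit{Step 2:}} partition of $G_{\nu,\ell}$.

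As in R.~Ma\~n\'e's proof of the entropy formula \cite{Ma}, we record the position more precisely before each long gap between marked times. For $n\ge2$, tile $\R^D$ by cubes of diameter $b_n$. Color them periodically with at most $(C\Lambda^{3(n-1)/\beta})^D$ colors, so that two points of the same color at distance at most $b_1$ lie in the same cube.

Choose data for each $x\in G_{\nu,\ell}$. Sort the points by their marked times, and by the color of $g^mx$ for each marked $m$ which is followed by the next marked time after $n\ge2$ steps. The sum of the numbers $n-1$ is at most $\vartheta\ell$. So the number of classes is at most
$$(C\Lambda^{3/\beta})^{D\vartheta\ell}\sum_{q\le\vartheta\ell}\binom\ell q,$$
which is at most $e^{\gamma\ell}$ if $\vartheta$ is small.

\medskip
\underline{\textit{Step 3:}} the classes are taut, with room to spare.

Let $x,x'$ be in the same class and put $w_m=g^mx'-g^mx$. Assume that $|w_0|\le2a^{-i}$ and that $|w_m|\le2\varepsilon_\nu=b_1$ for $m\le i$. We use the data of $x$. Let $m<m'\le i$ be consecutive marked times and $n=m'-m$. By the coloring, $|w_m|\le b_n$. The $\beta$-H\"older constant of $Dg^n$ is at most $n\Lambda^{2n}\le\Lambda^{3n}$. Hence
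$$\|w_{m'}-Lw_m\|_{m'}\le J^2\Lambda^{3n}b_n^\beta\|w_m\|_m=J^{-1}\|w_m\|_m.$$
Call $m$ expanding if $\|w_m\|_m=\|w_m^E\|_m$. The last estimate shows that we always have $\|w^V_{m'}\|_{m'}\le a^n\|w_m\|_m$, and that $\|w^E_{m'}\|_{m'}\ge a^n\|w_m\|_m$ if $m$ is expanding.

Put $u_m=a^{-m}\|w_m\|_m$. If $m$ is expanding, then so is $m'$, and $u_{m'}\ge u_m$. If $m'$ is not expanding, then $u_{m'}\le u_m$. So the maximum of $u_m$ over the marked times $m\le i$ is attained at the first or at the last one. The last one is at least $i-\vartheta\ell$, so this maximum is at most $2Ja^{-i+\vartheta\ell}$. Any time comes at most $\vartheta\ell$ steps after a marked one. Thus for all $m\le i$,
$$|w_m|\le2J^2(aA)^{\vartheta\ell}a^{m-i}\le\tfrac12a^{m-i+\gamma\ell},$$
provided that $(2a_0\Lambda)^\vartheta<2^\gamma$ and that $\ell$ is large.

We have proved the implication of Definition \ref{taut} with doubled bounds in the hypotheses and a halved bound in the conclusion. By uniform continuity, a small enough neighborhood of a class is taut for all maps close enough to $g|_M$. We let $U_{\nu,\ell}$ be the union of such open neighborhoods.
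\end{proof}

\subsection{Proof of the Main Theorem}
Fix $h'>h_{top}(f)$, $R'>R(f)$, and $\eta,K,s$ as in Proposition \ref{main}. Let $p$ be a large integer, and put $A=e^{pR'}$, $H=ph'$ and $a_0=(C_1A)^{1/r}$. We may assume that $A\ge A_0$, $A^\eta\ge2$ and $2a_0\le A^{1/r+\eta}$.

We extend $f^p$ to a map $g$ of $\R^D$ by composing with the nearest point projection onto $M$ and multiplying by a cutoff function. For the interval we take $D=1$ and use a bounded linear extension operator. If $p$ is large, the Euclidean Lipschitz constant of $f^p$ is less than $A/2$. So there is $\Lambda$ such that $g$ is an $(A,\Lambda)$-map, and so is the extension $g'$ of $(f')^p$ for every $f'$ which is $C^1$ close to $f$ and lies in the given $C^r$ bounded set.

Take $\gamma$ from Proposition \ref{main}. It may be decreased, and we assume that $e^\gamma\le A^\eta$ and $(C\Lambda)^{k\gamma}\le A^\eta$, with $C$ as in Fact 0. Let $U_{\nu,\ell}$ be the sets of Proposition \ref{pesin}.

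Since $H>h_{top}(g|_M)$, for each $\nu$ and all large $\Delta$ the first assumption of Proposition \ref{main} holds for $g$ with $\varepsilon_\nu/2$. It then holds with $\varepsilon_\nu$ for $g'$ close to $g$. Put
$$\Theta=e^{p\,\Phi_k(h',R')}A^{((k+2)^2+1)\eta}.$$
The two propositions give integers $\ell_\nu$ such that the following holds for each multiple $\ell\ge\ell_\nu$ of $K$, and each $g'$ close enough to $g$ in terms of $\nu$ and $\ell$.

\medskip
\textbf{Fact 1:} For any disc $\sigma$, the set $\sigma^{-1}U_{\nu,\ell}$ is covered by at most $\Theta^\ell$ charts $\psi$ such that $(g')^\ell\sigma\psi$ is a disc.
\medskip

We enlarge the $\ell_\nu$ so that $\sum_\nu\sum_{\ell\ge\ell_\nu}A^{-\eta\ell}\le1/2$. The union of the sets $U_{\nu,\ell}$ to which Fact 1 applies has full measure for every ergodic measure of $g|_M$, hence for every invariant one. The set of invariant measures is compact, and the measure of an open set is lower semicontinuous on it. So there is a finite family $\mathcal U$ of these sets whose union $U$ satisfies $\mu(U)>1-\gamma$ for every invariant probability $\mu$.

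Considering limits of empirical measures, we find $n_1$ such that every $g$-orbit segment of length $n_1$ in $M$ has at most $\gamma n_1$ points outside $U$. As $U$ is open and $M$ is compact, this persists for $g'$ close to $g$. We fix such a $g'$, for which Fact 1 also holds for all members of $\mathcal U$. The choice $g'=g$ is allowed.

We code the first $n$ steps of a $g'$-orbit by a word. If the current point lies in some $U_{\nu,\ell}\in\mathcal U$ and at least $\ell$ steps remain, we write the letter $(\nu,\ell)$ and advance $\ell$ steps. If there is no such set, we write the letter $*$ and advance one step. The letter $*$ occurs at most $\gamma n+O(1)$ times. Since $A^{-\eta}+\sum_{\mathcal U}A^{-\eta\ell}\le1$, induction on $n$ shows that there are at most $A^{\eta n}$ words of total duration $n$.

Let $\sigma$ be a disc. Along each word we apply Fact 1 for the letters $(\nu,\ell)$ and Fact 0 for the letters $*$. This covers $I^k$ by the images of at most
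$$A^{\eta n}\,\Theta^n\,(C\Lambda)^{k\gamma n+O(1)}=O\big((\Theta A^{2\eta})^n\big)$$
$C^1$ maps $\psi:I^k\to I^k$ such that $(g')^n\sigma\psi$ is a disc. The implied constant does not depend on $\sigma$. A disc has volume at most one, so by the area formula the same quantity bounds $\vol((g')^n\sigma)$. Therefore
$$v_k(f')\le\frac1p\log(\Theta A^{2\eta})=\Phi_k(h',R')+\big((k+2)^2+3\big)\eta R'.$$
We conclude by letting $\eta\to0$, $h'\to h_{top}(f)$ and $R'\to R(f)$. \hfill$\square$

\subsection{Proof of Corollary \ref{jumps}}
Put $\mathcal I(f)=\limsup_n\frac1n\log\int\|\wedge Df^n\|\,dx$. For $r>1$ one has $h_{top}(f)\le\mathcal I(f)$, by F.~Przytycki \cite{Pr} for diffeomorphisms and by S.~Newhouse \cite{Ne} for maps. In local coordinates, $\|\wedge^kDf^n\|$ is bounded by a constant times the sum of the Jacobians of $f^n$ along the coordinate $k$-planes. So Fubini's theorem bounds $\int\|\wedge^kDf^n\|\,dx$ by a constant times $\sup_\sigma\vol(f^n\sigma)$. For a diffeomorphism and $k=d$, this integral does not depend on $n$. Hence for $f'$ close or equal to $f$,
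$$h_{top}(f')\le\mathcal I(f')\le\max\big(0,v_1(f'),\dots,v_{d'}(f')\big).$$
As $\Phi_k$ is nonnegative and nondecreasing in $k$, the corollary follows from the Main Theorem and (\ref{simple}). \hfill$\square$

\section{Proof of Proposition \ref{sharp}}

The upper bounds come from the Main Theorem. The lower bounds rest on the following examples.

\begin{prop}\label{example}
Let $k\ge2$. There is $c_k>0$ such that for all large $\lambda$ there is a $C^r$ map $f$ of $\mathbb S^1\times(\mathbb S^k)^3$ with
$$h_{top}(f)=0,\qquad R(f)=r\log\lambda+\tfrac12\log2,\qquad\spr_k(f)\ge c_k\lambda^k.$$
\end{prop}

Two ideas are taken from the $C^1$ example of \cite{OAI}: a circle coordinate serves as a clock which can stop, and auxiliary coordinates store exponentially small predictions of the future. To reach the constant $k/r$, we make the predictions oscillate in all $k$ directions and amplify them at the lowest rate that class $C^r$ allows.

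\subsection{A prediction function}
We write $\mathbb S^k=\R^k\cup\{\infty\}$ and $B_t=\{|w|\le t\}$. Let $\xi_t:\mathbb S^k\to[0,1]$ be smooth, equal to $1$ on $B_t$, and supported in the interior of $B_{t+1}$.

Choose $N\ge c_k\lambda^k$ disjoint closed balls of radius $5/\lambda$ in the interior of $B_1$, and let $\mathcal D$ be their union. There is a smooth map $g:\mathbb S^k\to\mathbb S^k$ such that
\begin{itemize}
\item $g$ maps each of these balls onto $B_5$ by a homothety of ratio $\lambda$;
\item $|g|\ge5$ outside $\mathcal D$, $|g|\le6$ on $B_4$, and $g(w)=\infty$ for $|w|\ge5$.
\end{itemize}
Indeed, since $k\ge2$, Hopf's degree theorem extends the direction $g/|g|$ from a neighborhood of $\partial\mathcal D$ to $B_5\setminus\mathcal D$, with degree $N$ on $\partial B_5$. The modulus is then chosen freely. Counting the preimages of $0$ shows that $g$ has degree $N$. Note that $g^2=\infty$ outside $\mathcal D$.

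Put $\Gamma=2\lambda^{2r}$ and $\chi_0(w)=(1-\xi_1(w))w$, and define
$$\chi=\chi_0+\sum_{j\ge1}\Gamma^{-j}\chi_j,\qquad\chi_j(w)=\chi_0(g^{2j}w)\prod_{m=0}^{j-1}\xi_3(g^{2m+1}w),$$
with $\chi_j=0$ where the product vanishes. For $j\ge1$ and $w$ in the support of $\chi_j$, the points $w,\dots,g^{2j-2}w$ are interior to $\mathcal D$, and $g^{2j-1}w\in B_4$. So $\chi_j$ is smooth, supported in $\mathcal D$ and bounded by $6$, and the maps $g^m$, $m<2j$, are homotheties of ratio $\lambda^m$ near such a point $w$. By Leibniz's rule the derivatives of order $l$ of $\chi_j$ are $O(j^l\lambda^{2jl})$. By interpolation its $C^r$ norm is $O(j^{r+1}\lambda^{2jr})$.

Thus $\chi:\mathbb S^k\to\mathbb S^k$ is of class $C^r$. For large $\lambda$ it maps $B_2$ into itself, and it is the identity on $\{|w|\ge2\}$. It vanishes at the points whose $g$-orbit stays in $\mathcal D$. The identity $\chi(w)=\chi_0(w)+\Gamma^{-1}\xi_3(gw)\chi(g^2w)$ gives
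\begin{equation}\label{predict}
\Gamma\chi(w)=\chi(g^2w)\in B_6\qquad\text{whenever }|gw|\le3.
\end{equation}
We put $e(w)=w-\chi(w)$ and $\kappa(w)=\xi_6(w)w$, with value $0$ at $\infty$. Both map $\mathbb S^k$ to $\R^k$, and $|e|\le4$. Let $\tau:\mathbb S^k\times\mathbb S^k\to[0,1]$ be a smooth function whose zero set is the compact set
$$Y=\{(\chi(y),\chi(gy)):\ y\in\mathbb S^k\}.$$

\subsection{Proof of Proposition \ref{example}}
We write $\mathbb S^1=\R/10\mathbb Z$. Choose smooth functions $a,b,\omega:\mathbb S^1\to[0,1]$ such that, for $t\in[0,10]$:
\begin{itemize}
\item $a=0$ on $[2,4]$ and $a=1$ outside $[1,5]$;
\item $b=1$ on $[1,5]$ and $b=0$ outside $(1/2,6)$;
\item $\omega$ vanishes exactly at $0$ and $10$, $\omega=1$ on $[5,6]$, and $t+\omega(t)\le10$.
\end{itemize}
For $(t,u,v,z)\in\mathbb S^1\times(\mathbb S^k)^3$, put $w=v+b(t)\kappa(z)$ and $c=a(t)\xi_2(w)$. We define $f(t,u,v,z)=(t',u',v',z')$ by
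\begin{align*}
t'&=t+\omega(t)+\tau(u,v),\\
u'&=v+b(t)\big(\kappa(z)-e(v+\kappa(z))\big),\\
v'&=(1-c)\,\chi(gw)+c\,\kappa(\Gamma u),\\
z'&=e(gw).
\end{align*}
Translations and dilations act smoothly on $\mathbb S^k$. The formula for $v'$ is a convex combination in $\R^k$ when $|w|<4$, and it means $\chi(gw)$ when $|w|>3$. Hence $f$ is of class $C^r$.

Call a point \textbf{valid} if there is $y\in\mathbb S^k$ with $(u,v)=(\chi(y),\chi(gy))$, and with $z=e(gy)$ or $b(t)=0$.

\medskip
\underline{\textit{Step 1:}} if $t\in[2,4]$, the image point is valid.

Here $b=1$ and $c=0$, so that $(u',v',z')=(\chi(w),\chi(gw),e(gw))$.

\medskip
\underline{\textit{Step 2:}} for a valid point, $(u',v')=(\chi(gy),\chi(g^2y))$. If moreover $t\in[2,10]$, then $t'\in[2,10]$ and the image point is valid.

Either $b(t)=0$ or $v+\kappa(z)=gy$, so $u'=v$. We also have $w=\chi(gy)+b(t)e(gy)$. Suppose that $b(t)=1$ or $|gy|\ge2$. Then $w=gy$. If $c\ne0$ we have $|gy|\le3$, and the two points combined in $v'$ coincide by (\ref{predict}). So $v'=\chi(g^2y)$. In the remaining case, $a(t)=1$ and $w$ lies on the segment from $\chi(gy)$ to $gy$, which is contained in $B_2$. Then $c=1$, and $v'=\chi(g^2y)$ by (\ref{predict}) again.

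Now let $t\in[2,10]$. Since $\tau(u,v)=0$, we have $t'=t+\omega(t)\in[2,10]$. If $b(t)=1$, then $z'=e(g^2y)$. If $b(t)<1$, then $t>5$, so $t'\ge6$ and $b(t')=0$. In both cases the image is valid.

\medskip
\underline{\textit{Step 3:}} entropy and growth of the derivative.

Lift the coordinate $t$ along an orbit to a nondecreasing sequence with increments at most $2$. If it were unbounded, it would meet $[2,4]+10q$ for some integer $q$. By Steps 1 and 2 it would then never exceed $10q+10$, a contradiction. So it converges, and $\omega+\tau$ tends to zero along the orbit. Hence all recurrent points lie in $X=\{0\}\times Y\times\mathbb S^k$.

Points of $X$ are valid. By Step 2, the set $X$ is forward invariant, the coordinates $(u,v)$ at time $n$ are $(\chi(g^ny),\chi(g^{n+1}y))$, and $z'=e(gv)$ on $X$. The $g$-orbit of $y$ either stays in $\mathcal D$ or reaches $\infty$. So each orbit in $X$ lands on one of the fixed points
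$$P_0=(0,0,0,e(g(0))),\qquad P_\infty=(0,\infty,\infty,0).$$
By Poincar\'e recurrence, the Dirac masses at these points are the only ergodic measures. The variational principle gives $h_{top}(f)=0$.

Near $P_0$ we have $(u',v',z')=(v,\Gamma u,e(gv))$, and near $P_\infty$ we have $(u',v',z')=(v,\infty,0)$. The differentials of the nonnegative functions $\omega$ and $\tau$ vanish at both points. So the spectral radius of $Df$ is $\sqrt\Gamma$ at $P_0$ and $1$ at $P_\infty$. The limit of $\frac1n\log\|Df^n\|_\infty$ is the supremum of the top Lyapunov exponents of the ergodic measures \cite{Sc}. Therefore $R(f)=\frac12\log\Gamma$.

\medskip
\underline{\textit{Step 4:}} action on homology.

Let $\iota(y)=(0,\chi(y),\chi(gy),0)$. As $\chi$ has degree one, $\iota_*[\mathbb S^k]\ne0$. By Step 2, the maps $f\circ\iota$ and $\iota\circ g$ differ only in their last coordinates, which take values in $\R^k$. They are thus homotopic, and $f_*\iota_*[\mathbb S^k]=N\iota_*[\mathbb S^k]$. \hfill$\square$

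\subsection{Products with toral maps}
Fix $0\le j\le k$ and $\epsilon>0$, and put $q=k-j$. We first choose a $C^r$ map $F$ of zero entropy with $R:=R(F)$ arbitrarily large.

If $q\ge2$, Proposition \ref{example} gives such a map with $\log\spr_q(F)\ge(q/r-\epsilon)R$. If $q\le1$, let $F$ be the map $x\mapsto e^Rx$ of the circle $\R\cup\{\infty\}$. For $q=0$ we use that $\spr_0(F)=1$. For $q=1$ we use the classical oscillating curve (see \cite{Y87})
$$\sigma(y)=y^{(m+1)r+1}\sin(y^{-m}),\qquad0\le y\le1,$$
which is of class $C^r$. The number of its oscillations of amplitude at least $e^{-nR}$ is of order $\exp\big(nRm/((m+1)r+1)\big)$, and each contributes a definite length to $F^n\sigma$. Taking $m$ large gives $v_1(F)\ge(1/r-\epsilon)R$.

If $j=0$ put $f=F$. Otherwise let $f$ be the product of $F$ with the map $x\mapsto Lx$ of $\mathbb T^j$, where $L=\lfloor\exp(R\min(\rho,j)/j)\rfloor$. Then $R(f)=R$ and $h_{top}(f)=j\log L\le\rho R$, so $f\in\mathcal F_\rho$. Products of discs give
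$$v_k(f)\ge\Big(\min(\rho,j)+\frac{k-j}r-\epsilon\Big)R-j\log2.$$
If $j\ne k-1$, the K\"unneth formula gives the same lower bound for $\log\spr_k(f)$.

Letting $R\to\infty$ and $\epsilon\to0$, and maximizing over $j$, we get the first equality of Proposition \ref{sharp}. For the second, it suffices to see that the term $j=k-1$ can be omitted from $\Phi_k(\rho,1)$. If $\rho\ge k-1+1/r$, it is at most the term $j=k$. If $\rho\le k-2+1/r$, then $k\ge2$ and it is at most the term $j=k-2$. \hfill$\square$

\end{document}
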